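\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\HS}{\mathrm{HS}}

\title{Euclidean embeddings of finite unions of Euclidean sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a metric space which is the union of $k$ subsets, each isometric to a subset of Hilbert space, embeds into Hilbert space with distortion $O(\log^2k)$. For this problem of K.~Makarychev and Y.~Makarychev, the known bounds were $\Omega(\log k)$ and $2^{O(k)}$. More generally, if each subset embeds with distortion $D$, then the union embeds with distortion $O_D(k^{D-1}\log^2k)$. For every $D>\sqrt2$ a positive power of $k$ is necessary.
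\end{abstract}

\section{Introduction}
In 1985, Bourgain showed that a metric space with $k$ points embeds into Hilbert space with distortion $O(\log k)$ (see \cite{bourgain}). In 1995, Linial, London and Rabinovich showed that this order cannot be improved (see \cite{llr}). In 2016, K.~Makarychev and Y.~Makarychev answered a question of Naor by showing that the union of two sets of Euclidean distortions $D_1$ and $D_2$ has Euclidean distortion at most $7D_1D_2+2(D_1+D_2)$ (see \cite{mm}). An ultrametric counterpart had been found by Mendel and Naor (see \cite{mn}).

One of the problems left open in \cite{mm} is what happens for a union of $k$ sets, each of which embeds isometrically. Single points are such sets, so the distortion can be of order $\log k$. Adding the sets one at a time costs a constant factor per set and gives $2^{O(k)}$. We know of no earlier subexponential bound.

We prove that the growth is polylogarithmic: the distortion is $O(\log^2k)$. If the sets are only assumed to embed with distortion $D$, the bound becomes $O(D^{7/2}k^{D-1}\log^2k)$. This change of behaviour is real. For each $D>\sqrt2$ we construct unions whose distortion is a positive power of $k$, with an exponent that tends to $1/2$ as $D$ grows. In the isometric case we do not determine the exact power of the logarithm, which lies between $1$ and $2$.

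The starting point is the gluing lemma of Kuijpers for $p$-adic Lipschitz functions (see \cite{kuijpers}, and \cite{cm} for a version with retractions). There a function is extended from each of finitely many pieces, and every point uses the extension of the piece nearest to it. By the ultrametric inequality, the Lipschitz constant does not depend on the number of pieces. In a general metric space this rule produces jumps. We apply it at every scale, replace the nearest piece by the first nearby piece in a random order, and average. A point then passes through about $\log k$ pieces. For isometric pieces, each passage can be made to multiply the Lipschitz constant by only $1+O(1/\log k)$, so these factors have a bounded product.

Several other ingredients are borrowed. The combination of nearest points with Kirszbraun's theorem is from \cite{mm}. The random order and the estimate for the jumps are those of Calinescu, Karloff and Rabani \cite{ckr} and Fakcharoenphol, Rao and Talwar \cite{frt}. Lee and Naor \cite{ln} used averages over random partitions to extend Lipschitz maps, and our way of combining scales is in the spirit of measured descent \cite{klmn}. The lower bound iterates Lindenstrauss's linearization argument \cite{lindenstrauss} for badly complemented Euclidean subspaces, which were used in a similar way in \cite{jl}.

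\section{Preliminary notions and facts}
All Hilbert spaces are real, and logarithms are natural. Constants implied by $O(\cdot)$ are absolute unless a subscript indicates otherwise.

\begin{definition}
Let $D\geq1$. A metric space $(A,d)$ is \emph{$D$-Euclidean} if there is a map $\varphi$ from $A$ to a Hilbert space such that
\[d(x,y)\leq\norm{\varphi(x)-\varphi(y)}\leq D\,d(x,y)\qquad(x,y\in A).\]
The infimum of such $D$ is denoted by $c_2(A)$. We write $c(k,D)$ for the supremum of $c_2(X)$ over all metric spaces $X$ that are unions of $k$ subsets, each $D$-Euclidean in the induced metric.
\end{definition}

We use two classical theorems.

\begin{theorem}[Kirszbraun \cite{kirszbraun}]\label{thm_kirszbraun}
A Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same Lipschitz constant.
\end{theorem}

\begin{theorem}[Kashin \cite{kashin}]\label{thm_kashin}
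There is $\kappa>0$ such that, for every even $q$, some subspace $U\subset\R^q$ of dimension $q/2$ satisfies $\norm{u}_1\geq\kappa\sqrt q\,\norm{u}_2$ for all $u\in U$.
\end{theorem}

We also use that every abelian group carries a translation invariant mean, and that a Lipschitz map from $\R^n$ to a Hilbert space is differentiable almost everywhere (see \cite{bl}).

\begin{definition}
Let $t_1,\ldots,t_k$ be real numbers and let $\prec$ be a linear order on $\{1,\ldots,k\}$. An index $j$ is a \emph{record} if $t_j<t_i$ for all $i\prec j$.
\end{definition}

The following estimates are standard. Throughout, $h=1+\frac12+\cdots+\frac1k$.

\begin{lemma}\label{lemma_records}
Let $\prec$ be uniformly random and let $R$ be the number of records. Let $\lambda\geq1$ and $P=\prod_{i=1}^k(1+\frac{\lambda-1}{i})$. Then
\[\E R\leq h,\qquad \E\lambda^R\leq P\leq\lambda k^{\lambda-1},\qquad \E(R\lambda^R)\leq\lambda hP.\]
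\end{lemma}
\begin{proof}
Breaking ties can only create records, so we may assume that $t_1<\cdots<t_k$. Then $i$ is a record exactly when it precedes $1,\ldots,i-1$. These events are independent and have probabilities $1/i$. Hence $\E R=h$ and $\E\lambda^R=P$. Differentiation in $\lambda$ gives $\E(R\lambda^R)=\lambda P\sum_i(i+\lambda-1)^{-1}\leq\lambda hP$. The bound on $P$ follows from $\sum_{i=2}^k1/i\leq\log k$.
\end{proof}

The next lemma truncates a Hilbert space at a variable scale.

\begin{lemma}\label{lemma_truncation}
For every Hilbert space $H$ there is a map $\Psi$ from $H\times[0,\infty)$ to a Hilbert space such that $\Psi(u,0)=0$ for all $u$, and
\[\tfrac12\min\{\norm{u-v}^2,s^2\}\leq\norm{\Psi(u,s)-\Psi(v,t)}^2\leq\norm{u-v}^2+2(s-t)^2.\]
\end{lemma}
\begin{proof}
Write $a=\norm{u-v}^2$. The kernel
\[K((u,s),(v,t))=2\int_0^\infty e^{-\xi a}\,s^2e^{-\xi s^2}\,t^2e^{-\xi t^2}\,d\xi\]
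is positive semidefinite, because $e^{-\xi\norm{u-v}^2}$ is so for each $\xi\geq0$ (see \cite{schoenberg}). Choose $\Psi$ with these inner products. Then $\norm{\Psi(u,s)}=s$. If $(s,t)\neq(0,0)$, then $K=2s^2t^2/(a+s^2+t^2)$, and therefore
\[\norm{\Psi(u,s)-\Psi(v,t)}^2=\frac{(s^2+t^2)\,a}{a+s^2+t^2}+\frac{(s^2-t^2)^2}{a+s^2+t^2}.\]
The first term lies between $\frac12\min\{a,s^2\}$ and $a$. The second is at most $2(s-t)^2$.
\end{proof}

\section{Existence of Euclidean embeddings}
Our main result is the following.

\begin{theorem}\label{thm_main}
For all $k\geq2$ and $D\geq1$ we have $c(k,D)=O(D^{7/2}k^{D-1}\log^2k)$. In particular, $c(k,1)=O(\log^2k)$.
\end{theorem}

\begin{remark}\label{remark_finite}
It is enough to treat finite spaces. Indeed, embeddings of all finite subsets of $X$ with a common distortion bound combine to an embedding of $X$ into an ultraproduct of Hilbert spaces. Similarly, to extend a Hilbert space valued Lipschitz map $f$ from $S$ to $X$, it is enough to extend $f|_{S\cap Y}$ to $Y$, with a uniform constant, for all finite $Y$ containing a fixed point of $S$. One then takes a pointwise weak limit along an ultrafilter. We may also assume that all the pieces are nonempty.
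\end{remark}

The proof has three steps. We begin by moving a Lipschitz map from one piece to another (Lemma \ref{lemma_transfer}). Next we glue the resulting maps and obtain an extension theorem for unions (Theorem \ref{thm_extension}). Finally we extend the embedding of each piece and combine truncations of these extensions.

When $X$ is finite and $A\subset X$ is nonempty, we fix for each $x\in X$ a nearest point $p_A(x)\in A$.

\begin{lemma}[Transfer between pieces]\label{lemma_transfer}
Let $A$ and $A'$ be nonempty subsets of a finite metric space, with $A'$ being $D$-Euclidean. Let $g$ be a $\Lambda$-Lipschitz map from $A$ to a Hilbert space $H$, and let $0<\varepsilon\leq1$. Then there is a $\Lambda D\sqrt{1+\varepsilon}$-Lipschitz map $g':A'\to H$ such that
\[\norm{g'(b)-g(a)}\leq\frac{4\Lambda}{\sqrt\varepsilon}\,d(a,b)\qquad(a\in A,\ b\in A').\]
\end{lemma}
\begin{proof}
Let $\varphi:A'\to H'$ witness that $A'$ is $D$-Euclidean. Write $p=p_A$ and $\rho(b)=d(b,A)$. We give each point of $A'$ an orthogonal coordinate of its own:
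\[\hat b=\bigl(\varphi(b),\sqrt{2/\varepsilon}\,\rho(b)\,e_b\bigr)\in H'\oplus\ell_2(A').\]
For distinct $b,b'\in A'$,
\begin{align*}
\norm{g(p(b))-g(p(b'))}^2&\leq\Lambda^2\bigl(d(b,b')+\rho(b)+\rho(b')\bigr)^2\\
&\leq\Lambda^2(1+\varepsilon)\Bigl(d(b,b')^2+\frac2\varepsilon\bigl(\rho(b)^2+\rho(b')^2\bigr)\Bigr)\\
&\leq\Lambda^2(1+\varepsilon)\norm{\hat b-\hat b'}^2.
\end{align*}
By Theorem \ref{thm_kirszbraun}, the map $\hat b\mapsto g(p(b))$ extends to a $\Lambda\sqrt{1+\varepsilon}$-Lipschitz map $\hat g$ on $H'\oplus\ell_2(A')$. Put $g'(b)=\hat g(\varphi(b),0)$. This map has the stated Lipschitz constant, and
\[\norm{g'(b)-g(p(b))}\leq\Lambda\sqrt{1+\varepsilon}\sqrt{2/\varepsilon}\,\rho(b)\leq2\Lambda\rho(b)/\sqrt\varepsilon.\]
For $a\in A$ we have $\rho(b)\leq d(a,b)$ and $d(p(b),a)\leq2d(a,b)$. The required inequality follows.
\end{proof}

For the rest of this section we fix
\[\varepsilon=\frac1{Dh},\qquad\lambda=D\sqrt{1+\varepsilon},\qquad M=\frac4{\sqrt\varepsilon},\qquad B=6MP,\qquad L=13\lambda hB,\]
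with $P$ as in Lemma \ref{lemma_records}. Since $\lambda\leq D+1/(2h)$ and $\log k\leq h$, we have $P=O(Dk^{D-1})$. Consequently,
\begin{equation}\label{eq_L}
L=O\bigl(D^{5/2}k^{D-1}\log^{3/2}k\bigr).
\end{equation}

\begin{theorem}[Gluing over a union]\label{thm_extension}
Let $X=A_1\cup\cdots\cup A_k$ be a metric space in which every $A_j$ is $D$-Euclidean. Let $f$ be a $1$-Lipschitz map from a nonempty set $S\subset X$ to a Hilbert space $H$. Then $f$ has an $L$-Lipschitz extension $F:X\to H$. If $X$ is finite, one can arrange in addition that
\begin{equation}\label{eq_close}
\norm{F(x)-f(p_S(x))}\leq B\,d(x,S)\qquad(x\in X).
\end{equation}
\end{theorem}
\begin{proof}
By Remark \ref{remark_finite}, assume that $X$ is finite and the pieces are nonempty. Put $A_0=S$, $d_j(x)=d(x,A_j)$ and $p_j=p_{A_j}$.

Let $\sigma$ range over the sequences of distinct elements of $\{1,\ldots,k\}$. Write $\abs\sigma$ for the length of $\sigma$ and $A_\sigma$ for the piece indexed by its last entry, with $A_\emptyset=A_0$. Starting from $g_\emptyset=f$, Lemma \ref{lemma_transfer} gives $\lambda^{\abs\sigma}$-Lipschitz maps $g_\sigma:A_\sigma\to H$ such that
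\begin{equation}\label{eq_transfer}
\norm{g_{\sigma j}(b)-g_\sigma(a)}\leq M\lambda^{\abs\sigma}d(a,b)\qquad(a\in A_\sigma,\ b\in A_j).
\end{equation}
These maps are fixed before any random choice is made.

\medskip\noindent\textbf{Construction of $F$.}
Let $\prec$ be a uniformly random order on $\{1,\ldots,k\}$, and place $0$ before all other indices. Independently, let $\theta$ be uniform in $[0,1)$, and put $r_n=2^{\theta-n}$ for $n\in\Z$. For $x\in X$, let $\ell_n(x)$ be the $\prec$-first index $j$ with $d_j(x)\leq r_n$. The sequence $\ell_n(x)$ is nondecreasing for $\prec$. It equals $0$ when $n$ is sufficiently negative, and it ends at the index of a piece containing $x$.

Let $\sigma_n(x)$ list the distinct nonzero values of $\ell_m(x)$, $m\leq n$, in order of appearance. Each of them is a record for $d_1(x),\ldots,d_k(x)$. Thus $\abs{\sigma_n(x)}\leq R_x$, where $R_x$ is the number of these records. Define
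\[z_n(x)=g_{\sigma_n(x)}\bigl(p_{\ell_n(x)}(x)\bigr).\]
This sequence is eventually constant. Call its final value $z(x)$, and put $F(x)=\E z(x)$.

If $\ell_{n+1}(x)=\ell_n(x)$, then $z_{n+1}(x)=z_n(x)$. Otherwise \eqref{eq_transfer} gives $\norm{z_{n+1}(x)-z_n(x)}\leq M\lambda^{R_x}(r_n+r_{n+1})$. Summing, we obtain
\begin{equation}\label{eq_tail}
\norm{z(x)-z_n(x)}\leq3M\lambda^{R_x}r_n\qquad(n\in\Z).
\end{equation}
If $x\in S$, then $\ell_n(x)=0$ for all $n$, so $F(x)=f(x)$. If $x\notin S$, take $n$ with $r_{n+1}<d_0(x)\leq r_n$. Then $z_n(x)=f(p_0(x))$ and $r_n<2d_0(x)$. So \eqref{eq_close} follows from \eqref{eq_tail} and Lemma \ref{lemma_records}.

\medskip\noindent\textbf{The Lipschitz constant.}
Fix $x,y\in X$ and write $\delta=d(x,y)$. Let $I_j$ be the closed interval with endpoints $d_j(x)$ and $d_j(y)$. Its length is at most $\delta$. Let $J$ consist of $0$ and the records for the numbers $\min\{d_j(x),d_j(y)\}$, $1\leq j\leq k$, and write $\abs J=1+R'$. Note that $J$, $R_x$ and $R_y$ do not depend on $\theta$. We claim that
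\begin{equation}\label{eq_jump}
\norm{z(x)-z(y)}\leq\lambda^{R_x}\delta+8M\bigl(\lambda^{R_x}+\lambda^{R_y}\bigr)\sum_{j\in J}\ \sum_{n:\,r_n\in I_j}r_n.
\end{equation}
\begin{description}
\item[Case 1: $\ell_n(x)=\ell_n(y)$ for all $n$.] Then $z(x)=g_\sigma(x)$ and $z(y)=g_\sigma(y)$ for the same $\sigma$. The first term of \eqref{eq_jump} suffices.
\item[Case 2: $\ell_n(x)\neq\ell_n(y)$ for some $n$.] Take the least such $n$. Then $\sigma_{n-1}(x)=\sigma_{n-1}(y)$, and hence
\[\norm{z_{n-1}(x)-z_{n-1}(y)}\leq\lambda^{R_x}(\delta+2r_{n-1}).\]
Together with \eqref{eq_tail} and $M\geq4$, this gives
\[\norm{z(x)-z(y)}\leq\lambda^{R_x}\delta+8M\bigl(\lambda^{R_x}+\lambda^{R_y}\bigr)r_n.\]
Let $j$ be the $\prec$-earlier of $\ell_n(x)$ and $\ell_n(y)$. Exactly one of $d_j(x)$ and $d_j(y)$ is at most $r_n$, so $r_n\in I_j$. For $i\prec j$, both $d_i(x)$ and $d_i(y)$ exceed $r_n$, so $j\in J$.
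\end{description}
This proves \eqref{eq_jump}. Averaging over $\theta$, we have
\[\E_\theta\sum_{n:\,r_n\in I_j}r_n=\int_{\{t:\,2^t\in I_j\}}2^t\,dt\leq\frac{\delta}{\log2}\leq\frac32\,\delta.\]
Moreover $\lambda^ab\leq a\lambda^a+b\lambda^b$ for $a,b\geq0$. So Lemma \ref{lemma_records} gives
\[\E\bigl(\lambda^{R_x}(1+R')\bigr)\leq P+2\lambda hP\leq3\lambda hP,\]
and the same holds with $R_y$. We conclude that
\[\norm{F(x)-F(y)}\leq\E\norm{z(x)-z(y)}\leq(P+72\lambda hMP)\,\delta\leq L\delta.\qedhere\]
\end{proof}

\begin{remark}
Extend the embedding of each $A_j$ by Theorem \ref{thm_extension}, and take the direct sum of these extensions and the functions $d(\cdot,A_j)$. This already gives distortion $O(DL\sqrt k)$. To remove the factor $\sqrt k$, we arrange that only about $\log k$ summands are nonzero at any given point.
\end{remark}

In view of \eqref{eq_L}, Theorem \ref{thm_main} follows from this more precise statement.

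\begin{theorem*}
If $X=A_1\cup\cdots\cup A_k$ and every $A_j$ is $D$-Euclidean, then $c_2(X)\leq18DL\sqrt h$.
\end{theorem*}
\begin{proof}
Assume again that $X$ is finite and the pieces are nonempty, and keep the notation $d_j$, $p_j$ and $R_x$. Let $\Delta$ be the diameter of $X$. Choose $1$-Lipschitz maps $f_j:A_j\to H_j$ with $\norm{f_j(a)-f_j(a')}\geq d(a,a')/D$. Let $F_j:X\to H_j$ be their extensions from Theorem \ref{thm_extension}, satisfying \eqref{eq_close}. The maps
\[u_j(x)=\bigl(F_j(x)/L,\ d_j(x)\bigr)\in H_j\oplus\R\]
are $\sqrt2$-Lipschitz. For a uniformly random order $\prec$ on $\{1,\ldots,k\}$, put
\[\rho_j(x)=\min\bigl(\{\Delta\}\cup\{d_i(x)\mid i\prec j\}\bigr),\qquad w_j(x)=\max\{\rho_j(x)-d_j(x),0\}.\]
The function $w_j$ is $2$-Lipschitz, and $w_j(x)=0$ unless $j$ is a record for $d_1(x),\ldots,d_k(x)$. With $\Psi_j$ given by Lemma \ref{lemma_truncation} for $H_j\oplus\R$, define
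\[\Phi_\prec(x)=\bigoplus_{j=1}^k\Psi_j\bigl(u_j(x),w_j(x)\bigr).\]
Let $\Phi$ be the direct sum of the maps $\Phi_\prec/\sqrt{k!}$ over all orders. Then $\norm{\Phi(x)-\Phi(y)}^2=\E\norm{\Phi_\prec(x)-\Phi_\prec(y)}^2$.

Fix distinct $x,y\in X$ and write $\delta=d(x,y)$. At most $R_x+R_y$ summands of $\Phi_\prec$ differ at $x$ and $y$. By Lemma \ref{lemma_truncation}, each contributes at most $10\delta^2$ to the squared distance. Hence
\begin{equation}\label{eq_upper}
\norm{\Phi(x)-\Phi(y)}^2\leq20h\delta^2.
\end{equation}
For the opposite bound, put
\[\tau=\frac{\delta}{12DB},\qquad\eta=\frac\delta{2DL}.\]
The choice of $L$ gives $\tau\geq2h\eta$. We first show that
\begin{equation}\label{eq_separate}
d_j(x)\leq\tau\quad\Longrightarrow\quad\norm{u_j(x)-u_j(y)}\geq\eta.
\end{equation}
\begin{description}
\item[Case 1: $d_j(y)\geq2\tau$.] The last coordinates of $u_j(x)$ and $u_j(y)$ differ by at least $\tau\geq\eta$.
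\item[Case 2: $d_j(y)<2\tau$.] Then $d(p_j(x),p_j(y))\geq\delta-3\tau$. By \eqref{eq_close},
\[\norm{F_j(x)-F_j(y)}\geq\frac{\delta-3\tau}D-3B\tau\geq\frac\delta D-6B\tau=L\eta.\]
\end{description}
This proves \eqref{eq_separate}.

As $j$ runs through the records for $x$, the intervals $[d_j(x),\rho_j(x))$ partition $[0,\Delta)$, and their lengths are $w_j(x)$. Those that meet $[0,\tau)$ have $d_j(x)\leq\tau$ and total length at least $\tau$. By Markov's inequality, $R_x\leq2h$ with probability at least $1/2$. In that event, some $j$ satisfies
\[d_j(x)\leq\tau\qquad\text{and}\qquad w_j(x)\geq\frac\tau{2h}\geq\eta.\]
By \eqref{eq_separate} and Lemma \ref{lemma_truncation}, this $j$ contributes at least $\eta^2/2$ to the squared distance. Therefore
\[\norm{\Phi(x)-\Phi(y)}\geq\frac\eta2=\frac\delta{4DL}.\]
With \eqref{eq_upper}, the distortion of $\Phi$ is at most $4DL\sqrt{20h}\leq18DL\sqrt h$.
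\end{proof}

\section{Existence of unions with large distortion}
We now show that a power of $k$ cannot be avoided in Theorem \ref{thm_main} once $D>\sqrt2$.

\begin{theorem}\label{thm_lower}
For every $D>\sqrt2$ there are $\alpha(D)>0$ and $c_D>0$ such that $c(k,D)\geq c_Dk^{\alpha(D)}$ for all $k$. One can take $\alpha(D)\to1/2$ as $D\to\infty$.
\end{theorem}

The examples are unions of linear subspaces of finite-dimensional normed spaces. Fix $D>1$ and an integer $q\geq2$. Let $N$ be the norm on $\R^q$ whose dual norm is given by
\[N^*(b)^2=(1-D^{-2})\norm{b}_\infty^2+D^{-2}\norm{b}_2^2=\max_i\Bigl(b_i^2+D^{-2}\sum_{l\neq i}b_l^2\Bigr).\]
The norm $N$ is nondecreasing in the absolute value of each coordinate. By duality,
\begin{equation}\label{eq_N}
\norm{a}_2^2\leq N(a)^2\leq a_i^2+D^2\sum_{l\neq i}a_l^2\qquad(1\leq i\leq q).
\end{equation}
For a normed space $W$ and $x\in W^q$, we therefore have two norms
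\[\abs x=\Bigl(\sum_i\norm{x_i}^2\Bigr)^{1/2}\qquad\text{and}\qquad\norm{x}_N=N(\norm{x_1},\ldots,\norm{x_q}).\]

\begin{definition}
Let $U\subset\R^q$ be a nonzero subspace and let $\mu\geq1$. Call $U$ \emph{$\mu$-spread} if $\norm{s}_N\geq\mu\abs s$ for every finite-dimensional Hilbert space $S$ and every $s\in U\otimes S\subset S^q$.
\end{definition}

We write $\norm{\cdot}_\HS$ for the Hilbert--Schmidt norm of a linear map between Hilbert spaces.

\begin{lemma}\label{lemma_iteration}
Suppose that $U$ is $\mu$-spread, and put $\gamma=\mu^2\dim U/q$. For every $m\geq0$ there are a finite-dimensional normed space $W$, a nonzero subspace $S$ on which the norm is Hilbertian, and subspaces $E_1,\ldots,E_{q^m}$ containing $S$, with the following properties.
\begin{enumerate}
\item Each $E_j$ has a Hilbertian norm $\abs{\cdot}_j$ with $\abs x_j\leq\norm x\leq D\abs x_j$.
\item Let $X=\bigcup_jE_j$. If $F$ is a $1$-Lipschitz map from $X$ to a Hilbert space and $F|_S$ is linear, then $\norm{F|_S}_\HS^2\leq\gamma^{-m}\dim S$.
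\end{enumerate}
\end{lemma}
\begin{proof}
For $m=0$, take $W=S=E_1=\R$. Given the data for $m$, put $W'=W^q$ and $S'=U\otimes S$, and equip $W'$ with the norm
\[\norm{x}'=\inf_{s\in S'}\bigl(\norm{x-s}_N+\mu\abs s\bigr).\]
By \eqref{eq_N} and $\mu\geq1$, we have $\abs x\leq\norm x'\leq\norm x_N$. In particular, each coordinate copy of $W$ in $W'$ is isometric to $W$. Since $U$ is $\mu$-spread, $\norm s'=\mu\abs s$ on $S'$, so this restriction is Hilbertian. For $i\leq q$ and $j\leq q^m$, define
\[E_{ij}=\{x\in W'\mid x_i\in E_j,\ x_l\in S\text{ for }l\neq i\},\qquad\abs x_{ij}^2=\abs{x_i}_j^2+\sum_{l\neq i}\norm{x_l}^2.\]
Every $E_{ij}$ contains $S^q$, and hence $S'$. The norm $\abs\cdot_{ij}$ is Hilbertian. By \eqref{eq_N}, for $x\in E_{ij}$,
\[\abs x_{ij}^2\leq\abs x^2\leq(\norm x')^2\leq\norm{x_i}^2+D^2\sum_{l\neq i}\norm{x_l}^2\leq D^2\abs x_{ij}^2.\]
This is the first property.

For the second, let $X'=\bigcup_{i,j}E_{ij}$. For a subspace $V\subset S^q$, choose an invariant mean $\nu$ on $V$. It acts weakly on bounded functions with values in a Hilbert space. For a $1$-Lipschitz map $G$ from $X'$ to a Hilbert space, put
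\[G^V(x)=\nu\bigl(v\mapsto G(x+v)-G(v)\bigr).\]
This is defined because $X'+V=X'$. The map $G^V$ is $1$-Lipschitz. By invariance, $G^V(x+v)=G^V(x)+G^V(v)$ for $x\in X'$ and $v\in V$. In particular, $G^V$ is linear on $V$.

Now let $F$ be $1$-Lipschitz on $X'$, with $T=F|_{S'}$ linear. The map $F_1=F^{S'}$ satisfies $F_1(x+s)=F_1(x)+Ts$ for $x\in X'$ and $s\in S'$. Hence $F_2=F_1^{S^q}$ is $1$-Lipschitz on $X'$, linear on $S^q$, and equal to $T$ on $S'$.

The set $X'$ contains each of the $q$ coordinate copies of $X$. Apply the induction hypothesis to $F_2$ on each copy and add the results. The squared Hilbert--Schmidt norm of $F_2$ on $(S^q,\abs\cdot)$ is then at most $q\gamma^{-m}\dim S$. Restricting to $S'$, whose norm is $\mu\abs\cdot$, we find
\[\norm T_\HS^2\leq q\mu^{-2}\gamma^{-m}\dim S=\gamma^{-m-1}\dim S'.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lower}]
We first show that the space $X$ of Lemma \ref{lemma_iteration} satisfies $c_2(X)\geq\gamma^{m/2}$. Let $F$ be a map from $X$ to a Hilbert space with
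\[\norm{x-y}/K\leq\norm{F(x)-F(y)}\leq\norm{x-y}.\]
Choose $s_0\in S$ at which $F|_S$ is differentiable. Its derivative $T$ satisfies $\norm{Ts}\geq\norm s/K$. Every $E_j$ contains $s_0$, so the maps $x\mapsto(F(s_0+tx)-F(s_0))/t$ are defined and $1$-Lipschitz on $X$ for $t>0$. Their pointwise weak limit along an ultrafilter, as $t\to0$, is $1$-Lipschitz and equals $T$ on $S$. The lemma gives
\[K^{-2}\dim S\leq\norm T_\HS^2\leq\gamma^{-m}\dim S,\]
as claimed. If $\gamma>1$, we take $m=\lfloor\log k/\log q\rfloor$ and obtain
\[c(k,D)\geq\gamma^{-1/2}k^{\alpha},\qquad\alpha=\frac{\log\gamma}{2\log q}.\]
It remains to choose $q$, $U$ and $\mu$.

\medskip\noindent\textbf{Any $D>\sqrt2$.}
Take $q\geq D^2(1+D^4)$ with $q>(D^2-1)/(D^2-2)$. Put
\[U=\Bigl\{u\in\R^q\Bigm|\sum_iu_i=0\Bigr\},\qquad\mu^2=1+\frac{D^2-1}q.\]
Then $\gamma=(1-1/q)\mu^2>1$. To check that $U$ is $\mu$-spread, let $s\in U\otimes S$ with $\abs s=1$. Write $a_i=\norm{s_i}$, and assume that $a_1$ is the largest of these numbers. Since $s_1=-\sum_{l\neq1}s_l$, the Cauchy--Schwarz inequality gives $1-a_1^2\geq1/q$.
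\begin{description}
\item[Case 1: $a_1\geq D^2a_l$ for all $l\neq1$.] For $b=(a_1,D^2a_2,\ldots,D^2a_q)$ we have $\langle a,b\rangle=N^*(b)^2=1+(D^2-1)(1-a_1^2)$. Hence $N(a)^2\geq\langle a,b\rangle\geq\mu^2$.
\item[Case 2: $a_1<D^2a_l$ for some $l\neq1$.] Then $1-a_1^2\geq1/(1+D^4)$. Since $N(a)N^*(a)\geq1$,
\[N(a)^2\geq\frac1{1-(1-D^{-2})(1-a_1^2)}\geq1+\frac{D^2-1}{D^2(1+D^4)}\geq\mu^2.\]
\end{description}

\medskip\noindent\textbf{Large $D$.}
Let $q$ be the largest even integer with $q\leq D^2$, and take $U$ from Theorem \ref{thm_kashin}. Since $N^*(1,\ldots,1)^2\leq2$, we have $N(a)\geq\norm a_1/\sqrt2$. Let $s\in U\otimes S$ and let $\xi$ be a standard Gaussian vector in $S$. The vector $(\langle s_i,\xi\rangle)_i$ lies in $U$. Taking expectations in Kashin's inequality and using the convexity of $\norm\cdot_2$, we obtain
\[\sqrt{2/\pi}\,\sum_i\norm{s_i}\geq\kappa\sqrt q\;\bigl\lVert(\E\abs{\langle s_i,\xi\rangle})_i\bigr\rVert_2=\kappa\sqrt q\,\sqrt{2/\pi}\,\abs s.\]
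For large $D$, the subspace $U$ is therefore $\mu$-spread with $\mu=\kappa\sqrt{q/2}\geq1$. Now $\gamma=\kappa^2q/4$, and so $\alpha\to1/2$ as $D\to\infty$.
\end{proof}

\begin{remark}
We have shown that $c(k,1)$ lies between constant multiples of $\log k$ and $\log^2k$, and that $c(k,D)$ lies between two positive powers of $k$ for each fixed $D>\sqrt2$. We do not know whether $c(k,1)=O(\log k)$, which would extend Bourgain's theorem from points to Euclidean sets with no loss. Nor do we know whether a power of $k$ is needed when $1<D\leq\sqrt2$. Our arguments depend on Kirszbraun's theorem and give no information on the corresponding problem from \cite{mm} for unions of subsets of $\ell_p$, $p\neq2$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{bl} Y.~Benyamini and J.~Lindenstrauss. \emph{Geometric Nonlinear Functional Analysis, Vol.~1}. American Mathematical Society, 2000.
\bibitem{bourgain} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel J. Math.}, 52:46--52, 1985.
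\bibitem{ckr} G.~Calinescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34:358--372, 2004.
\bibitem{cm} R.~Cluckers and F.~Martin. A definable, $p$-adic analogue of Kirszbraun's theorem on extensions of Lipschitz maps. arXiv:1502.03036.
\bibitem{frt} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. System Sci.}, 69:485--497, 2004.
\bibitem{jl} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 26:189--206, 1984.
\bibitem{kashin} B.~S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 41:334--351, 1977.
\bibitem{kirszbraun} M.~D. Kirszbraun. \"Uber die zusammenziehende und Lipschitzsche Transformationen. \emph{Fund. Math.}, 22:77--108, 1934.
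\bibitem{klmn} R.~Krauthgamer, J.~R. Lee, M.~Mendel, and A.~Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.}, 15:839--858, 2005.
\bibitem{kuijpers} T.~Kuijpers. Lipschitz extensions of definable $p$-adic functions. arXiv preprint, February 2014.
\bibitem{ln} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160:59--95, 2005.
\bibitem{lindenstrauss} J.~Lindenstrauss. On nonlinear projections in Banach spaces. \emph{Michigan Math. J.}, 11:263--287, 1964.
\bibitem{llr} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica}, 15:215--245, 1995.
\bibitem{mm} K.~Makarychev and Y.~Makarychev. A union of Euclidean metric spaces is Euclidean. \emph{Discrete Anal.}, Paper No.~14, 2016.
\bibitem{mn} M.~Mendel and A.~Naor. Ultrametric skeletons. \emph{Proc. Natl. Acad. Sci. USA}, 110:19256--19262, 2013.
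\bibitem{schoenberg} I.~J. Schoenberg. Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.}, 44:522--536, 1938.
\end{thebibliography}

\end{document}
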